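\documentclass[letterpaper,11pt]{article}
\usepackage[hmargin=1in,vmargin=1in]{geometry}
\usepackage{amsmath,amssymb}

\title{Polylogarithmic Hardness of Vertex Deletion\\ and Project Scheduling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}[1][Proof]{\begin{trivlist}
    \item[\hskip\labelsep {\bf #1}.]}{\hfill $\square$\end{trivlist}}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\List}{\operatorname{List}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

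\begin{document}
\maketitle

\begin{abstract}
We prove that Feedback Vertex Set on directed graphs, DAG Vertex
Deletion, and the deadline version of the Discrete Time-Cost Tradeoff
problem cannot be approximated within a factor $(\log N)^{c}$ for any
$c<1/13$, unless \textsc{NP} has quasi-polynomial time algorithms. The
best previous results rule out every constant factor. As Feedback
Vertex Set has an $O(\log N\log\log N)$-approximation algorithm, this
determines its approximability up to the exponent of the logarithm.

The hard instances have the structure that Svensson obtained from the
Unique Games Conjecture: either the vertices can be almost partitioned
into $k$ solutions, or every solution contains almost all vertices. We
obtain this gap directly from Label Cover, by a reduction whose size is
only singly exponential in a polynomial in $k$ and the inverse error.
Both can therefore be taken to be powers of $\log N$.
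\end{abstract}

\section{Introduction}\label{sec:intro}

A vertex deletion problem asks for the fewest vertices whose removal
gives a graph some prescribed property. We study two such problems on
directed graphs. In \emph{Feedback Vertex Set (FVS)} the remaining graph
must be acyclic. In \emph{DAG Vertex Deletion (DVD)} the input is an
acyclic graph together with an integer $k$, and no path of length $k$
may remain. The length of a path or cycle is its number of vertices.

On graphs with $N$ vertices, FVS can be approximated within a factor
$O(\log N\log\log N)$ by the work of Seymour~\cite{Sey95} and Even et
al.~\cite{ENSS98}. The same holds for the Feedback Arc Set problem,
which is equivalent to FVS with respect to approximation~\cite{ENSS98}.
For DVD, repeatedly deleting all vertices of a path of length $k$ is a
$k$-approximation.

Much of the interest in DVD comes from project scheduling. In the
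\emph{Deadline problem}, the deadline version of the Discrete Time-Cost
Tradeoff problem, we pay to shorten activities that are subject to
precedence constraints, and we want to finish the project on time as
cheaply as possible (Section~\ref{sec:timecost} has the definition).
Skutella~\cite{Sku98} gave constant factor algorithms that may overrun
the deadline by a constant factor, and Daboul, Held and
Vygen~\cite{DHV20} gave an algorithm whose guarantee is half the depth
of the precedence order. Svensson~\cite{Sve13} showed that the Deadline
problem is at least as hard to approximate as DVD.

The first strong lower bounds for these problems relied on Khot's Unique
Games Conjecture (UGC)~\cite{Khot02}. Under the UGC, Guruswami et
al.~\cite{GHMRC11} ruled out every constant factor for FVS.
Svensson~\cite{Sve13} proved a structured version of this result for
both FVS and DVD: for constants $k$ and $\epsilon$, it is hard to tell
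graphs that can be almost partitioned into $k$ solutions from graphs in
which every solution has a $1-\epsilon$ fraction of the vertices.
Guruswami and Lee~\cite{GL16} gave a simpler proof for FVS, which also
finds short cycles in the soundness case. In September 2026, preprints
of OpenAI gave a proof of the UGC~\cite{OAI-UG}, which makes these
results unconditional. Companion preprints give direct proofs that FVS
is \textsc{NP}-hard to approximate within any constant~\cite{OAI-FVS},
and Vertex Cover within any constant below~$2$~\cite{OAI-VC}.

All of these results concern fixed constants, and~\cite{OAI-FVS}
explicitly leaves open how fast the ratio for FVS must grow with $N$. To
our knowledge, no explicit super-constant lower bound was known for FVS,
DVD or the Deadline problem. We prove a polylogarithmic one. It follows
from a version of Svensson's theorem in which the parameters may grow
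with the input.

\begin{theorem}\label{thm:main}
Let $k$, $1/\epsilon$ and $1/\delta$ be integers that are at least $2$,
and let $K=k/\epsilon+1/(\delta\epsilon^2)$. Given these parameters and
a 3SAT formula $\varphi$ of size $n\geq2$, each of the following can be
computed deterministically. Here $\tilde O$ hides a fixed power of
$\log K$.
\begin{description}
\item[FVS:] In time $2^{\tilde O(K^4\log n+kK^6)}$, a loopless directed
graph $G=(V,A)$ such that:
\begin{itemize}
\item \emph{(Completeness):} if $\varphi$ is satisfiable, there are
disjoint sets $V_j\subseteq V$, $j\in\Z_k$, each of size at least
$\frac{1-\epsilon}{k}|V|$, such that every arc inside their union goes
from some $V_j$ to $V_{j+1}$.
\item \emph{(Soundness):} if $\varphi$ is unsatisfiable, every induced
subgraph with at least $\delta|V|$ vertices has a directed cycle of
length exactly $k$.
\end{itemize}
\item[DVD:] In time $2^{\tilde O((K^4\log n+kK^6)/\delta)}$, a directed
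acyclic graph $G=(V,A)$ such that:
\begin{itemize}
\item \emph{(Completeness):} if $\varphi$ is satisfiable, there are sets
$V_j$, $j\in\Z_k$, as above.
\item \emph{(Soundness):} if $\varphi$ is unsatisfiable, every induced
subgraph with at least $\delta|V|$ vertices has a path of length at
least $|V|^{1-\delta}\geq k$.
\end{itemize}
\end{description}
\end{theorem}

In the completeness case, any $k-1$ of the sets $V_j$ induce a graph
with no cycle and no path of length $k$. Their complement is thus a
solution of size at most $(\frac1k+\epsilon)|V|$. In the soundness case
every solution has more than $(1-\delta)|V|$ vertices. For constant
parameters the reductions run in polynomial time, and we recover the
main theorem of~\cite{Sve13} without using Unique Games. Letting the
parameters grow gives the following.

\begin{theorem}\label{thm:polylog}
Let $c<1/13$. Unless
$\textsc{NP}\subseteq\textsc{DTIME}(2^{(\log n)^{O(1)}})$, none of FVS,
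Feedback Arc Set, DVD and the Deadline problem has a polynomial time
$(\log N)^c$-approximation algorithm, where $N$ is the number of
vertices or activities.
\end{theorem}

For FVS and Feedback Arc Set this is optimal up to the value of $c$,
which we do not expect to be the right one. We do not know whether
$\textsc{P}\neq\textsc{NP}$ suffices for the conclusion. The case $k=2$
of Theorem~\ref{thm:main} also gives polylogarithmic bounds for Odd
Cycle Transversal and Vertex Cover (Corollary~\ref{cor:undirected}).

Our proof builds on the Vertex Cover reduction of
OpenAI~\cite{OAI-VC}, and we take three ideas from it. There are $d$
\emph{positions}, with an independent Label Cover constraint between
every two of them. Distances are measured by maximizing a sum of weights
over the consistent labelings of the positions. In the soundness
analysis, the Poincar\'e inequality turns a Lipschitz function of large
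variance into a large gradient, from which short lists of labels are
decoded. In~\cite{OAI-VC} each position has a separate weight for each
of its exponentially many labels. The graph is then doubly exponential
in $d$, so the error in its gap is no smaller than an inverse power of
$\log\log N$.

We add three ingredients. First, a position stores only
$\mathrm{poly}(d)$ numbers, and the weight of a label is their inner
product with a codeword. This saves an exponential, as the short code
of Barak et al.~\cite{BGHMRS15} does in a different setting. The weights
are then no longer bounded by a constant, a property that the analysis
in~\cite{OAI-VC} depends on. Second, to make up for this, we replace the
norm of~\cite{OAI-VC} by a shortest path metric in which a position can
be switched off at unit cost. Applying noise to the switches produces
lists that depend on only one endpoint of a constraint. Third, we give
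the space an isometry $T$ of order $k$ and draw an arc from $p$ to every
point near $Tp$. If all Lipschitz functions are concentrated, then every
large set comes close to an entire orbit of $T$, and so it contains a
closed walk of length $k$.

Section~\ref{sec:gadget} constructs and analyzes the metric space.
Section~\ref{sec:hardness} turns it into instances of FVS and DVD, and
Section~\ref{sec:timecost} treats the Deadline problem. The only
hardness results we use are the PCP theorem and parallel repetition; in
particular, no proof below depends on~\cite{OAI-UG,OAI-FVS,OAI-VC}.

\section{Preliminaries}\label{sec:prelim}

We write $[m]=\{1,\dots,m\}$, and $\log$ is to base $2$. The norm
$\|\cdot\|_2$ of a vector is its Euclidean norm.

\subsection{Noise, Variance and Normal Approximation}

We use the Fourier expansion of functions of a uniformly random set
$\sigma\subseteq[d]$; see~\cite{OD14}. Let
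$\chi_I(\sigma)=(-1)^{|I\cap\sigma|}$. A real or vector valued function
can be written as $f=\sum_{I\subseteq[d]}\hat f(I)\chi_I$, and
$\E\|f\|_2^2=\sum_I\|\hat f(I)\|_2^2$. If $f$ is real and changes by at
most $1$ when an element is added to or removed from $\sigma$, then
\begin{equation}\label{eq:influence}
\sum_I|I|\hat f(I)^2
=\frac14\sum_{j\in[d]}\E_\sigma\big(f(\sigma)-f(\sigma\triangle\{j\})\big)^2
\leq\frac d4 .
\end{equation}
For an integer $t\geq2$, the noise operator $\cN$ is given by
$\cN f(\sigma)=\E f(\sigma')$, where $\sigma'$ arises from $\sigma$ by
re-randomizing the membership of each element independently with
probability $1/t$. It satisfies $\cN\chi_I=\theta^{|I|}\chi_I$, where
$\theta=1-1/t$.

We need two classical inequalities. The \emph{Poincar\'e inequality}
says that a Lipschitz function $f$ of a uniform point of $[-1,1]^m$
satisfies
\begin{equation}\label{eq:poincare}
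\Var f\leq\E\|\nabla f\|_2^2 .
\end{equation}
(For $m=1$ it holds with the constant $4/\pi^2$, and the Efron--Stein
inequality extends it to products.) The \emph{Berry--Esseen theorem}
(see~\cite[Chapter~5]{OD14}) implies the following. If $X$ has variance
$s^2$ and is a sum of independent mean zero variables with values in
$[-1,1]$, then the distribution function of $X/s$ is everywhere within
$1/s$ of the standard normal one.

\subsection{Almost Orthogonal Vectors and Short Lists}\label{sec:code}

Let $\Sigma$ be a finite set, let $t\geq2$, and let $D$ be an integer
larger than $8t^2\log(2|\Sigma|)$.

\begin{lemma}\label{lem:code}
In time $2^{O(D)}$ one can find vectors
$u_b\in\{\pm1/\sqrt D\}^D$, $b\in\Sigma$, with
$|\ip{u_b}{u_{b'}}|\leq1/(2t)$ for all $b\neq b'$.
\end{lemma}
\begin{proof}
By Hoeffding's inequality, each vector chosen so far excludes at most a
fraction $2e^{-D/(8t^2)}<1/|\Sigma|$ of the $2^D$ candidates. A greedy
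search therefore succeeds.
\end{proof}

A \emph{block} is a vector $y=(y_l)_{l\in\Z_k}$ with $y_l\in\R^D$. For
$b\in\Sigma$ define the seminorm
$$
|y|_b=\max_{l\in\Z_k}|\ip{y_l}{u_b}|,
$$
and note that $|y|_b\leq\|y\|_2$. We also let
$$
\List(w)=\{b\in\Sigma:|w|_b>1/t\},\qquad
\cC=\Big\{w:\ip wy\leq\max_{b\in\Sigma}|y|_b\text{ for all blocks }y\Big\}.
$$
The set of blocks $\cC$ is convex, and its members have short lists.

\begin{lemma}\label{lem:list}
If $w\in\cC$, then $\|w\|_2\leq1$ and $|\List(w)|\leq2t$.
\end{lemma}
\begin{proof}
Taking $y=w$ gives $\|w\|_2^2\leq\|w\|_2$. Let $m=|\List(w)|$. For each
$b\in\List(w)$, place $\pm u_b$ in one of the $k$ components of an
otherwise zero block, so that its inner product with $w$ is $|w|_b$. The
sum $y$ of these $m$ blocks has $\ip wy\geq m/t$. By
Lemma~\ref{lem:code} it has $|y|_{b'}\leq1+m/(2t)$ for every
$b'\in\Sigma$. Hence $m/t\leq1+m/(2t)$.
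\end{proof}

\subsection{Label Cover}

A Label Cover instance $\cL=(U,W,E,[R],\{\pi_e\}_{e\in E})$ is a
bipartite graph with sides $U,W$ and no parallel edges, with a map
$\pi_e:[R]\to[R]$ for each edge. A labeling $\lambda:U\cup W\to[R]$
satisfies the edge $e=(v,v')\in U\times W$ if
$\pi_e(\lambda(v))=\lambda(v')$. We write $OPT(\cL)$ for the largest
fraction of edges that a labeling satisfies. The PCP
theorem~\cite{AS98,ALMSS98} and Raz's parallel repetition
theorem~\cite{Raz98}, applied to the clause-variable game, give the
following.

\begin{theorem}\label{thm:lc}
Given a 3SAT formula $\varphi$ of size $n\geq2$ and $\gamma\in(0,1/2]$,
one can compute in deterministic time $n^{O(\log(1/\gamma))}$ a Label
Cover instance $\cL$ with $R\leq(1/\gamma)^{O(1)}$ such that:
\begin{itemize}
\item \emph{(Completeness):} if $\varphi$ is satisfiable, then $OPT(\cL)=1$.
\item \emph{(Soundness):} if $\varphi$ is unsatisfiable, then $OPT(\cL)\leq\gamma$.
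\end{itemize}
\end{theorem}

\section{A Metric Gadget for Vertex Deletion Problems}\label{sec:gadget}

We associate a metric space with a Label Cover instance. A satisfying
labeling will give $k$ Lipschitz functions that fluctuate on a scale of
about $t$. If no good labeling exists, every Lipschitz function will
fluctuate on a scale of at most about $\sqrt{t\log t}$.

Throughout this section we fix integers $k\geq2$ and $t\geq5k$ and an
instance $\cL$, and we put
$$
d=t^2,\qquad \gamma=\frac1{4d^2},\qquad \Sigma=[R]^d .
$$
Let $D$ be the least perfect square larger than $8t^2\log(2|\Sigma|)$,
and let $(u_b)_{b\in\Sigma}$ be given by Lemma~\ref{lem:code}.

\subsection{Construction}

\paragraph{Points.}
A \emph{seed} $\omega=(e_{ij})_{1\leq i<j\leq d}$ assigns an edge of
$\cL$ to every pair of positions. For $i<j$, let $q_i(j)\in U$ and
$q_j(i)\in W$ be the endpoints of $e_{ij}$. The \emph{question} of
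position $i$ is $q_i(\omega)=(q_i(j))_{j\neq i}$. We think of
$b\in\Sigma$ as an answer that gives the label $b(j)$ to $q_i(j)$; the
entry $b(i)$ is not used.

The space $\cP$ consists of all triples $p=(\omega,\sigma,g)$, where
\begin{itemize}
\item $\omega$ is a seed,
\item $\sigma\subseteq[d]$ is the set of \emph{active} positions, and
\item $g=(g_1,\dots,g_d)$ consists of blocks
$g_i=(g_{i,l})_{l\in\Z_k}$ with all entries in $[-1,1]$.
\end{itemize}
In a random point, the three components are independent and uniform.

\paragraph{Distances.}
The \emph{view} of $(\omega,\sigma)$ consists of $\sigma$ and the
questions $q_i(\omega)$, $i\in\sigma$. The set of consistent answers is
$$
\Omega(\omega,\sigma)=\big\{(a_i)_{i\in\sigma}\in\Sigma^\sigma:
\pi_{e_{ij}}(a_i(j))=a_j(i)\text{ for all }i<j\text{ in }\sigma\big\}.
$$
It is nonempty, because different pairs constrain different entries. It
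depends only on the view, because an edge is determined by its
endpoints. For blocks $h_1,\dots,h_d$ we define the seminorm
$$
\|h\|_{\omega,\sigma}=\max_{a\in\Omega(\omega,\sigma)}\ \sum_{i\in\sigma}|h_i|_{a_i}.
$$
There are two kinds of moves between points.
\begin{itemize}
\item A \emph{slide} goes from $(\omega,\sigma,g)$ to
$(\omega',\sigma,g')$, where $(\omega,\sigma)$ and $(\omega',\sigma)$
have the same view. It costs $\|g-g'\|_{\omega,\sigma}$.
\item A \emph{toggle} goes from $(\omega,\sigma,g)$ to
$(\omega,\sigma\triangle\{j\},g)$ for some $j\in[d]$. It costs $1$.
\end{itemize}
Let $\dist(p,p')$ be the infimum of the total cost of a sequence of
moves from $p$ to $p'$. This is a pseudometric. It is at most $2d$,
since we can pass through $\sigma=\emptyset$. A function on $\cP$ is
$1$-Lipschitz exactly when no move changes it by more than the cost of
that move.

The \emph{shift} $T:\cP\to\cP$ fixes $\omega$ and $\sigma$ and replaces
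each $g_{i,l}$ by $g_{i,l-1}$. It preserves the costs of moves and the
distribution of $g$, and $T^k$ is the identity.

\paragraph{The grid.}
Cut $[-1,1]$ into $M=2d\sqrt D$ equal intervals. Let
$\Gamma\subseteq\cP$ be the finite set of points for which every entry
of $g$ is the midpoint of one of them. Note that $T\Gamma=\Gamma$.
Rounding each entry of $g$ to a nearest midpoint, with a fixed rule for
ties, gives $\bar g$ and a point $\bar p\in\Gamma$. If $p$ is a random
point, then $\bar p$ is uniform in $\Gamma$. Each entry moves by at most
$1/M$, so
\begin{equation}\label{eq:round}
\dist(p,\bar p)\leq\|g-\bar g\|_{\omega,\sigma}\leq d\sqrt D/M=1/2 .
\end{equation}
Define $\dist_\Gamma$ like $\dist$, but allowing only moves between
points of $\Gamma$.

\begin{lemma}\label{lem:grid}
For $p,p'\in\Gamma$ we have
$\dist(p,p')\leq\dist_\Gamma(p,p')\leq2\dist(p,p')+1$.
\end{lemma}
\begin{proof}
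The first inequality is clear. Take a sequence of moves from $p$ to $p'$
with cost $c$ and with $m\leq c$ toggles. Consecutive slides share a
view and can be merged at no extra cost, so we may assume there are at
most $m+1$ slides. Now round every point of the sequence. Toggles remain
toggles, and by~\eqref{eq:round} the cost of each slide grows by at most
$1$. The new cost is at most $c+m+1\leq2c+1$.
\end{proof}

\subsection{Completeness}

\begin{lemma}\label{lem:gadgetcomp}
If $OPT(\cL)=1$, then there are $1$-Lipschitz functions $X_l:\cP\to\R$,
$l\in\Z_k$, with $X_{l+1}(Tp)=X_l(p)$ and the following property. For
every $\rho>0$, the sets
$$
\Gamma_j=\{p\in\Gamma:X_j(p)>X_l(p)+\rho\text{ for all }l\neq j\},\qquad j\in\Z_k,
$$
together miss at most a fraction $12k/t+24\rho\sqrt{\log t}/t$ of $\Gamma$.
\end{lemma}
\begin{proof}
Let $\lambda$ satisfy all edges. Given a seed, define $a_i\in\Sigma$ by
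$a_i(j)=\lambda(q_i(j))$ for $j\neq i$ and $a_i(i)=1$. Then $a_i$
depends only on $q_i(\omega)$, and
$(a_i)_{i\in\sigma}\in\Omega(\omega,\sigma)$ for every $\sigma$. With
$\psi(y)=\max\{-1,\min\{1,y\}\}$, put
$$
X_l(\omega,\sigma,g)=\sum_{i\in\sigma}\psi\big(\ip{g_{i,l}}{u_{a_i}}\big).
$$
A toggle adds or removes one term, which has absolute value at most $1$.
A slide leaves the answers of the active positions unchanged, so it
changes $X_l$ by at most
$\sum_{i\in\sigma}|g_i-g_i'|_{a_i}\leq\|g-g'\|_{\omega,\sigma}$. Thus
$X_l$ is $1$-Lipschitz. Clearly $X_{l+1}(Tp)=X_l(p)$.

Now let $p$ be uniform in $\Gamma$. By Chebyshev's inequality,
$|\sigma|<d/4$ has probability at most $4/d\leq k/t$. Condition on
$\omega$ and on a set $\sigma$ with $|\sigma|\geq d/4$. The variables
$X_l$ are then independent and identically distributed.

Each entry of $g$ is symmetric, with variance
$\nu=(1-M^{-2})/3\in[\frac14,\frac13]$ and with fourth moment at most
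$\nu\leq4\nu^2$. So $Y=\ip{g_{i,l}}{u_{a_i}}$ is symmetric with
$\E Y^2=\nu$ and $\E Y^4\leq4\nu^2$. As $\psi(y)^2\geq y^2-y^4/4$, we
get $\E\psi(Y)^2\geq\nu-\nu^2\geq3/16$. The standard deviation $s$ of
$X_l$ is therefore at least $\sqrt{3d/64}\geq t/5$, and the
Berry--Esseen error for $X_l/s$ is at most $5/t$.

Let $Z$ be an independent standard normal variable with density $\phi$,
and let $\Lambda=\sqrt{2\ln t}\geq1$. The ratio $\phi(y)/\Pr[Z>y]$ is
increasing, and it is at most $y+1/y$ for $y>0$. Hence it is at most
$2\Lambda$ for all $y\leq\Lambda$. Since $\Pr[Z>\Lambda]\leq1/t$, every
real $x$ satisfies
$$
\Pr[x\leq Z\leq x+\rho/s]\leq\frac{2\Lambda\rho}{s}\Pr[Z>x]+\frac1t .
$$
We apply this with $x=X^*/s$, where $X^*=\max_{l\neq0}X_l$ is
independent of $X_0$. By Berry--Esseen and symmetry,
$\Pr[Z>X^*/s]\leq\Pr[X_0>X^*]+5/t\leq2/k$. Using Berry--Esseen once
more,
$$
\Pr[X^*\leq X_0\leq X^*+\rho]
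\leq\frac{10\Lambda\rho}{t}\cdot\frac2k+\frac1t+\frac{10}{t}.
$$
If $p$ lies in no $\Gamma_j$, then its largest coordinate exceeds the
maximum of the others by at most $\rho$. A union bound over the $k$
coordinates bounds the conditional probability of this by
$20\Lambda\rho/t+11k/t$. Finally, $20\Lambda\leq24\sqrt{\log t}$.
\end{proof}

\subsection{Soundness}

The following concentration theorem is the main step of the paper.

\begin{theorem}\label{thm:conc}
If $OPT(\cL)\leq\gamma$, then every $1$-Lipschitz function
$F:\cP\to\R$ satisfies
$$
\E_{\omega,\sigma}\big[\Var_g F(\omega,\sigma,g)\big]\leq110\,t\log t .
$$
\end{theorem}

Fix such a function $F$. Each of the finitely many functions
$F(\omega,\sigma,\cdot)$ is Lipschitz on the cube. By Rademacher's
theorem, almost every $g$ is an interior point at which all of them are
differentiable, and we consider only such $g$. Let
$f_i(\omega,\sigma,g)$ be the gradient of $F$ with respect to the block
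$g_i$. Sliding in direction $h$ shows that
\begin{equation}\label{eq:dual}
\sum_{i\in[d]}\ip{f_i(\omega,\sigma,g)}{h_i}\leq\|h\|_{\omega,\sigma}
\qquad\text{for all }h=(h_1,\dots,h_d).
\end{equation}
Taking $h$ with a single nonzero block gives $f_i\in\cC$.

All Fourier expansions and noise operators below act on $\sigma$, with
$\omega$ and $g$ fixed. For $i\neq j$ define
$$
w_i=\cN f_i,\qquad
w_{ij}=\cN\big[\sigma\mapsto f_i(\omega,\sigma\setminus\{j\},g)\big],\qquad
\Delta_{ij}=\|w_i-w_{ij}\|_2 .
$$
By convexity, $w_i$ and $w_{ij}$ lie in $\cC$. The quantity we shall
bound is
$$
Q=\E\sum_{i}\ip{f_i}{w_i}
 =\E_{\omega,g}\sum_i\sum_I\theta^{|I|}\|\hat f_i(I)\|_2^2 .
$$
We prove three claims: $Q$ controls the variance, $w_{ij}$ is usually
close to $w_i$, and the lists of $w_{ij}$ and $w_{ji}$ are rarely
consistent.

\begin{claim}\label{cl:var}
$\E_{\omega,\sigma}\Var_gF\leq Q+t/4$.
\end{claim}
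\begin{proof}
Fix $\omega$. The coefficient $\hat F(I)$ is a Lipschitz function of $g$
with gradient $(\hat f_i(I))_{i\in[d]}$. Parseval's identity gives
$\E_\sigma\Var_gF=\sum_I\Var_g\hat F(I)$. Since
$1\leq\theta^{|I|}+|I|/t$, the Poincar\'e
inequality~\eqref{eq:poincare} yields
$$
\E_\sigma\Var_gF\leq
\sum_I\theta^{|I|}\,\E_g\sum_i\|\hat f_i(I)\|_2^2
+\frac1t\,\E_g\sum_I|I|\hat F(I)^2 .
$$
A toggle changes $F$ by at most $1$, so by~\eqref{eq:influence} the last
term is at most $d/(4t)=t/4$. Now average over $\omega$.
\end{proof}

\begin{claim}\label{cl:stable}
$\E\sum_{i\neq j}\Delta_{ij}^2\leq4tQ$, where the sum is over ordered pairs.
\end{claim}
\begin{proof}
Fix $\omega$, $g$ and $i$. As
$\chi_I(\sigma\setminus\{j\})=\chi_{I\setminus\{j\}}(\sigma)$, we have
$$
w_i-w_{ij}=\sum_{I\ni j}\hat f_i(I)
\big(\theta^{|I|}\chi_I-\theta^{|I|-1}\chi_{I\setminus\{j\}}\big).
$$
The characters that occur here are all distinct, and therefore
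$$
\sum_{j\neq i}\E_\sigma\Delta_{ij}^2
\leq\sum_{I\neq\emptyset}2|I|\,\theta^{2|I|-2}\|\hat f_i(I)\|_2^2 .
$$
Now $|I|\theta^{|I|-1}\leq\sum_{m\geq0}\theta^m=t$ and
$\theta^{|I|-1}\leq2\theta^{|I|}$. So the right-hand side is at most
$4t\sum_I\theta^{|I|}\|\hat f_i(I)\|_2^2$. Sum over $i$ and average over
$\omega$ and $g$.
\end{proof}

For $i<j$, let $\cE_{ij}=\cE_{ji}$ be the event that there are
$b\in\List(w_{ij})$ and $b'\in\List(w_{ji})$ with
$\pi_{e_{ij}}(b(j))=b'(i)$.

\begin{claim}\label{cl:decode}
$\Pr[\cE_{ij}]\leq1/d$ for all $i<j$.
\end{claim}
\begin{proof}
Suppose that two seeds $\omega,\omega'$ give the same question to every
position other than $j$. If $j\notin\sigma'$, then $(\omega,\sigma')$
and $(\omega',\sigma')$ have the same view, and sliding from one to the
other with $g$ fixed is free. So $F(\omega,\sigma',\cdot)$ and
$F(\omega',\sigma',\cdot)$ are the same function and have the same
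gradient. Thus $w_{ij}$ depends on the seed only through the questions
of the positions other than $j$. Likewise, $w_{ji}$ depends on it only
through the questions of the positions other than $i$.

Condition on $\sigma$, on $g$, and on all edges of the seed except
$e_{ij}=(v,v')$, which remains uniform in $E$. The vertex $v$ enters
only the question of $i$, and $v'$ enters only the question of $j$.
Hence the set $\{b(j):b\in\List(w_{ij})\}$ is a function of $v$ alone,
and $\{b'(i):b'\in\List(w_{ji})\}$ is a function of $v'$ alone. By
Lemma~\ref{lem:list}, these sets have size at most $2t$.

Label each vertex of $\cL$ by a random element of its set, or
arbitrarily if that set is empty. An edge for which $\cE_{ij}$ holds is
satisfied with probability at least $1/(4t^2)$. Since
$OPT(\cL)\leq\gamma$, the conditional probability of $\cE_{ij}$ is at
most $4t^2\gamma=1/d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conc}]
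At each point $(\omega,\sigma,g)$, let $a\in\Omega(\omega,\sigma)$ be
the first tuple that attains the maximum defining
$\|(w_1,\dots,w_d)\|_{\omega,\sigma}$. Put
$$
y_i=\max\{0,\,|w_i|_{a_i}-1/t\}\quad\text{for }i\in\sigma,
\qquad y_i=0\quad\text{for }i\notin\sigma .
$$
Then $0\leq y_i\leq1$ by Lemma~\ref{lem:list}. Applying~\eqref{eq:dual}
with $h_i=w_i$ gives
\begin{equation}\label{eq:Qy}
Q\leq\E\sum_{i\in\sigma}|w_i|_{a_i}\leq t+\E\sum_iy_i .
\end{equation}

Let $i\neq j$, and suppose that
$\min\{y_i,y_j\}>\max\{\Delta_{ij},\Delta_{ji}\}$. Then both positions
are active, and $|w_{ij}|_{a_i}\geq|w_i|_{a_i}-\Delta_{ij}>1/t$. So
$a_i\in\List(w_{ij})$, and in the same way $a_j\in\List(w_{ji})$. As $a$
is consistent, $\cE_{ij}$ holds. It follows that at every point
$$
\min\{y_i,y_j\}^2\leq\Delta_{ij}^2+\Delta_{ji}^2+\mathbf 1[\cE_{ij}] .
$$
We sum over all ordered pairs, bounding each of the $d$ diagonal terms
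by $1$. Claims~\ref{cl:stable} and~\ref{cl:decode} give
\begin{equation}\label{eq:pairs}
\E\sum_{i,j\in[d]}\min\{y_i,y_j\}^2\leq2t^2+8tQ .
\end{equation}
If $y_{(1)}\geq\dots\geq y_{(d)}$ are the sorted values, the sum on the
left equals $\sum_m(2m-1)y_{(m)}^2$. Also
$\sum_{m\leq d}\frac1{2m-1}\leq1+\ln d\leq3\log t$. By Cauchy--Schwarz,
\begin{equation}\label{eq:cs}
\Big(\sum_iy_i\Big)^2\leq3\log t\sum_{i,j\in[d]}\min\{y_i,y_j\}^2 .
\end{equation}
If $Q\geq2t$, then \eqref{eq:Qy}, \eqref{eq:pairs} and \eqref{eq:cs}
combine to give
$$
Q^2/4\leq(Q-t)^2\leq3(2t^2+8tQ)\log t\leq27\,tQ\log t .
$$
Hence $Q\leq108\,t\log t$ in all cases, and Claim~\ref{cl:var} completes
the proof.
\end{proof}

\section{Hardness of Vertex Deletion}\label{sec:hardness}

Let $k,\epsilon,\delta,K$ and $\varphi$ be as in
Theorem~\ref{thm:main}, and let $r=\lceil\log k\rceil$. We take $t$ to
be the least power of two such that
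\begin{equation}\label{eq:params}
t\geq\frac{24k}{\epsilon}\quad\text{and}\quad
t\geq\frac{48\rho\sqrt{\log t}}{\epsilon},
\qquad\text{where}\quad
\rho=\Big\lceil125\,r\sqrt{(t\log t)/\delta}\,\Big\rceil .
\end{equation}
The second condition holds once $t/\log^2t$ exceeds a large constant
times $r^2/(\delta\epsilon^2)$. Therefore $t=\tilde O(K)$. Apply
Theorem~\ref{thm:lc} to $\varphi$ with $\gamma=1/(4t^4)$, and construct
the gadget of Section~\ref{sec:gadget} from the resulting instance
$\cL$.

\subsection{Feedback Vertex Set}\label{sec:fvs}

We prove the first part of Theorem~\ref{thm:main}. The reduction is
described first, and its two cases are Lemma~\ref{lem:fvscomp} and
Lemma~\ref{lem:fvssound}.

\subsubsection{Reduction}

We use an auxiliary graph $H$, which may have loops, and then remove the
loops by copying vertices.
\begin{itemize}
\item The graph $H$ has vertex set $\Gamma$. It has an arc $(p,p')$
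whenever $\dist_\Gamma(Tp,p')\leq\rho$.
\item The graph $G$ has vertex set $V=\Gamma\times[B]$, where
$B=2k/\delta$. It has an arc from $(p,s)$ to $(p',s')$ whenever $(p,p')$
is an arc of $H$ and $s\neq s'$.
\end{itemize}

We have $\log|E|=O(\log n\log t)$ and $\log|\Sigma|=O(t^2\log t)$, and
so $D=O(t^4\log t)$ and $\log M=O(\log t)$. Hence
\begin{equation}\label{eq:size}
|\Gamma|=|E|^{\binom d2}\,2^d\,M^{dkD}
\leq2^{O(t^4\log t\log n+kt^6\log^2t)}=2^{\tilde O(K^4\log n+kK^6)} .
\end{equation}
The cost of a move within $\Gamma$ is an integer multiple of
$1/(M\sqrt D)$, and we find it by trying at most $|\Sigma|^d$ tuples of
answers. A shortest path computation then gives $\dist_\Gamma$ exactly.
These steps and the search in Lemma~\ref{lem:code} take time polynomial
in the bound~\eqref{eq:size}.

\subsubsection{Completeness}

\begin{lemma}\label{lem:fvscomp}
If $OPT(\cL)=1$, then there are disjoint sets
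$\Gamma_j\subseteq\Gamma$, $j\in\Z_k$, each of size at least
$\frac{1-\epsilon}{k}|\Gamma|$, such that every arc of $H$ inside their
union goes from some $\Gamma_j$ to $\Gamma_{j+1}$.
\end{lemma}
\begin{proof}
Take the disjoint sets $\Gamma_j$ of Lemma~\ref{lem:gadgetcomp}.
By~\eqref{eq:params} they miss at most an $\epsilon$ fraction of
$\Gamma$. They have the same size, since $T\Gamma_j=\Gamma_{j+1}$.

Consider an arc $(p,p')$ with $p\in\Gamma_j$ and $p'\in\Gamma_l$, and
suppose that $l\neq j+1$. The function $X_{j+1}-X_l$ is larger than
$\rho$ at $Tp\in\Gamma_{j+1}$ and smaller than $-\rho$ at $p'$. This is
impossible, because the function is $2$-Lipschitz and
$\dist(Tp,p')\leq\rho$.
\end{proof}

The sets $V_j=\Gamma_j\times[B]$ are then as required in
Theorem~\ref{thm:main}.

\subsubsection{Soundness}

\begin{lemma}\label{lem:fvssound}
If $OPT(\cL)\leq\gamma$, then every $S\subseteq\Gamma$ with
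$|S|\geq\frac\delta2|\Gamma|$ contains points $p_j$, $j\in\Z_k$, not
necessarily distinct, such that $(p_j,p_{j+1})$ is an arc of $H$ for
every $j$.
\end{lemma}
\begin{proof}
Let $\eta=110\,t\log t$, and let $\|\cdot\|$ be the $L^2$ norm with
respect to a random point of $\cP$. If $F$ is $1$-Lipschitz,
Theorem~\ref{thm:conc} says that $\|F-\E_gF\|\leq\sqrt\eta$. The shift
fixes $\omega$ and $\sigma$ and preserves the distribution of $g$. So
the triangle inequality gives
\begin{equation}\label{eq:shift}
\|F\circ T^j-F\|\leq2\sqrt\eta\qquad\text{for every }j .
\end{equation}

We look for an orbit that stays close to $S$, by repeatedly doubling the
number of shifts under control. For $m=0,\dots,r$ define
$$
F_m(p)=\max_{0\leq j<2^m}\dist(T^jp,S).
$$
Each $F_m$ is $1$-Lipschitz, and
$F_{m+1}=\max\{F_m,F_m\circ T^{2^m}\}$. By~\eqref{eq:shift} we have
$\|F_{m+1}-F_m\|\leq2\sqrt\eta$, and so $\|F_r-F_0\|\leq2r\sqrt\eta$.

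The event $\bar p\in S$ has probability at least $\delta/2$, and
by~\eqref{eq:round} it implies $F_0(p)\leq1/2$. Some point $p$ in this
event must therefore satisfy
$$
F_r(p)\leq\xi:=\tfrac12+2r\sqrt{2\eta/\delta}.
$$
As $2^r\geq k$, for each $j\in\Z_k$ there is $p_j\in S$ with
$\dist(T^jp,p_j)\leq\xi$. Both $Tp_j$ and $p_{j+1}$ are within distance
$\xi$ of $T^{j+1}p$. Lemma~\ref{lem:grid} now gives
$$
\dist_\Gamma(Tp_j,p_{j+1})\leq4\xi+1
\leq3+119\,r\sqrt{(t\log t)/\delta}\leq\rho ,
$$
so $(p_j,p_{j+1})$ is an arc.
\end{proof}

To pass to $G$, let $S'\subseteq V$ have at least $\delta|V|$ vertices.
Let $S$ be the set of points of $\Gamma$ with at least $k$ copies in
$S'$. The other points contribute at most
$k|\Gamma|=\frac\delta2|V|$ vertices to $S'$, so
$|S|\geq\frac\delta2|\Gamma|$. Take the points $p_j$ of
Lemma~\ref{lem:fvssound}, and greedily choose pairwise distinct indices
$s_j$ with $(p_j,s_j)\in S'$. These $k$ vertices form a cycle of length
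$k$ in $G$. This proves the FVS part of Theorem~\ref{thm:main}.

\subsection{DAG Vertex Deletion}\label{sec:dvd}

For the second part of Theorem~\ref{thm:main} we arrange copies of $H$
in layers. The layering and the use of path lengths as colors follow
Svensson's gadget for DVD~\cite{Sve13}.

\subsubsection{Reduction}

Let $L=(2|\Gamma|/\delta)^{1/\delta}$, which is an integer.
\begin{itemize}
\item The graph $G$ has vertex set $V=\Gamma\times[L]$.
\item It has an arc from $(p,s)$ to $(p',s')$ whenever $(p,p')$ is an
arc of $H$ and $s<s'$.
\end{itemize}
This graph is acyclic, and by~\eqref{eq:size} it can be computed in the
stated time. Since $L\geq|\Gamma|$ and $\delta\leq1/2$, we have
$|V|^{1-\delta}\geq|\Gamma|\geq k$.

\subsubsection{Completeness}

Every arc of $G$ projects to an arc of $H$. So if $OPT(\cL)=1$, the sets
$V_j=\Gamma_j\times[L]$ given by Lemma~\ref{lem:fvscomp} have the
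required properties.

\subsubsection{Soundness}

\begin{lemma}\label{lem:dvdsound}
If $OPT(\cL)\leq\gamma$, then every $S\subseteq V$ with
$|S|\geq\delta|V|$ contains a path of length more than $\delta L/2$.
\end{lemma}
\begin{proof}
Suppose not. Color each $(p,s)\in S$ by the length $\ell(p,s)$ of the
longest path in $S$ that ends there. At most $\delta L/2$ colors are
used. Call $(p,s)\in S$ \emph{repeated} if some $(p,s')\in S$ with
$s'>s$ has the same color. For each $p$ and each color, at most one
vertex is not repeated. So at least $\frac\delta2|\Gamma|L$ vertices are
repeated, and some layer $s$ contains at least $\frac\delta2|\Gamma|$ of
them.

Let $(p,s)$ and $(p',s)$ be repeated vertices of this layer such that
$(p,p')$ is an arc of $H$. Choose $s'>s$ with $(p',s')\in S$ and
$\ell(p',s')=\ell(p',s)$. As $G$ has an arc from $(p,s)$ to $(p',s')$,
we get $\ell(p',s)>\ell(p,s)$. The color thus increases strictly along
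every step of the closed walk given by Lemma~\ref{lem:fvssound}, a
contradiction.
\end{proof}

By the choice of $L$ we have
$\delta L/2=|\Gamma|L^{1-\delta}\geq|V|^{1-\delta}$. This completes the
proof of Theorem~\ref{thm:main}.

\subsection{Polylogarithmic Factors}\label{sec:factors}

\begin{proof}[Proof of Theorem~\ref{thm:polylog}]
We may assume $c>0$. For a formula of large size $n$, apply
Theorem~\ref{thm:main} with
$$
k=\lceil\log n\rceil,\qquad\epsilon=1/k,\qquad\delta=1/2 .
$$
Then $K=3k^2$. Both reductions take time $2^{k^{13+o(1)}}$, which is
quasi-polynomial in $n$ and also bounds the number $N$ of vertices. As
$c<1/13$, we have $(\log N)^c\leq k/4$ for large $n$.

If the formula is satisfiable, there is a solution of size at most
$2|V|/k$, and a $(\log N)^c$-approximation algorithm returns one of size
at most $|V|/2$. If it is unsatisfiable, every solution has size more
than $|V|/2$. So such an algorithm for FVS or DVD decides 3SAT in
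quasi-polynomial time.

The approximation-preserving reductions from FVS to Feedback Arc
Set~\cite{ENSS98} and from DVD to the Deadline problem
(Theorem~\ref{thm:deadline}) change $\log N$ by at most a constant
factor. The same argument therefore applies to these two problems.
\end{proof}

For $k=2$, Theorem~\ref{thm:main} is a quantitative form of the hardness
of finding independent sets in almost bipartite graphs, which Bansal and
Khot~\cite{BK09} derived from the UGC. We record what it gives for
Vertex Cover and for Odd Cycle Transversal, the problem of making an
undirected graph bipartite by deleting vertices. For comparison, Vertex
Cover can be approximated within $2-\Theta(1/\sqrt{\log N})$~\cite{Kar09}.

\begin{corollary}\label{cor:undirected}
Unless $\textsc{NP}\subseteq\textsc{DTIME}(2^{(\log n)^{O(1)}})$, no
polynomial time algorithm approximates Odd Cycle Transversal within
$(\log N)^c$ for a constant $c<1/12$, or Vertex Cover within
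$2-(\log N)^{-c}$ for a constant $0<c<1/18$.
\end{corollary}
\begin{proof}
Take the FVS instance with $k=2$ and $\epsilon=1/\lceil\log n\rceil$,
and ignore the directions of the arcs. In the completeness case, $V_0$
and $V_1$ are disjoint independent sets of size at least
$\frac{1-\epsilon}2|V|$ each. In the soundness case, every independent
set has size less than $\delta|V|$.

With $\delta=1/4$, the minimum odd cycle transversal has size at most
$\epsilon|V|$ in the first case and more than $|V|/2$ in the second.
Here $K=O(\epsilon^{-2})$, so $\log N\leq\epsilon^{-12-o(1)}$. With
$\delta=\epsilon$, the gap for Vertex Cover is
$2(1-\epsilon)/(1+\epsilon)\geq2-4\epsilon$. Here $K=O(\epsilon^{-3})$,
so $\log N\leq\epsilon^{-18-o(1)}$. Both reductions take
quasi-polynomial time.
\end{proof}

\section{Discrete Time-Cost Tradeoff Problem}\label{sec:timecost}

An instance of the Deadline problem consists of a partially ordered set
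$(J,<)$ of activities, a cost function
$c_j:\R_{\geq0}\to\R_{\geq0}\cup\{\infty\}$ for each activity, and a
deadline. A solution chooses a duration $x_j$ for each activity and
costs $\sum_jc_j(x_j)$. It is feasible if the activities can be
scheduled between time $0$ and the deadline so that $j$ ends before $j'$
starts whenever $j<j'$.

The next theorem is due to Svensson~\cite{Sve13}. We include his
reduction, rescaled to integer durations, to make it clear that $k$ may
grow with the input.

\begin{theorem}\label{thm:deadline}
A DVD instance with $N$ vertices can be transformed in polynomial time
into a Deadline instance with $O(N^2)$ activities, such that a solution
of finite cost to either instance yields in polynomial time a solution
of the same cost to the other.
\end{theorem}
\begin{proof}
Let the DVD instance consist of $k\geq2$ and a graph $G$, whose vertices
$1,\dots,N$ are in topological order. An activity is \emph{rigid of
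length $z$} if it costs $0$ for durations at least $z$ and $\infty$ for
shorter ones. The Deadline instance is as follows.
\begin{itemize}
\item Each vertex $i$ has activities $l_i<m_i<r_i$. The activities $l_i$
and $r_i$ are rigid of lengths $ki$ and $k(N-i)$. The activity $m_i$
costs $0$ for durations at least $k$, and $1$ for shorter ones.
\item Each arc $(i,j)$ has a rigid activity $a_{ij}$ of length
$k(j-i-1)+1$, with $m_i<a_{ij}<m_j$.
\item The deadline is $kN+2k-2$.
\end{itemize}

Consider a feasible schedule of finite cost, and let $Z$ be the set of
vertices $i$ for which $m_i$ costs $1$. Write the start time of $m_i$ as
$ki+y_i$. The activity $l_i$ forces $y_i\geq0$. If $i\notin Z$, then
$r_i$ forces $y_i\leq k-2$, and each arc $(i,j)$ forces
$y_j\geq y_i+1$. So $G-Z$ has no path of length $k$.

Conversely, suppose that $G-Z$ has no path of length $k$. Give $m_i$
duration $0$ if $i\in Z$ and duration $k$ otherwise, and give each rigid
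activity its length. This costs $|Z|$. Let $y_j$ be the length of a
longest path in $G-Z$ whose last vertex has an arc to $j$, or $0$ if
there is none. Then $y_j\leq k-1$ for all $j$, and $y_j\leq k-2$ for
$j\notin Z$. Start $m_j$ at time $kj+y_j$, and start every rigid
activity as early as possible. Then $l_j$ ends before $m_j$ starts, and
$r_j$ ends by the deadline. If $i\notin Z$, then $a_{ij}$ ends at time
$kj+y_i+1\leq kj+y_j$. If $i\in Z$, it ends at time
$kj+y_i-k+1\leq kj$. The schedule is therefore feasible.
\end{proof}

\end{document}
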